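# K3 surfaces that satisfy weak approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that infinitely many K3 surfaces over $\mathbf Q(i)$ satisfy weak approximation. If $E$ is an elliptic curve over an imaginary quadratic field $k$ with complex multiplication by the ring of integers of $k$, we show that $\operatorname{Kum}(E\times E)$ satisfies weak approximation outside an explicit finite set of places. We also exhibit a K3 surface with a transcendental Brauer–Manin obstruction to weak approximation, and prove that this is the only obstruction. All results are unconditional.

## 1. Introduction

For a K3 surface $X$ over a number field $k$ there are inclusions
$$\overline{X(k)}\subset X(\mathbf A_k)^{\mathrm{Br}}\subset X(\mathbf A_k).$$
Wittenberg [Wi] gave the first K3 surface on which a transcendental Brauer class makes the second inclusion strict. The underlying question is whether the first inclusion is an equality, as conjectured by Skorobogatov [Sk].

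The group $\operatorname{Br}X$ is finite modulo constants [SZ]. So when $X(k)\ne\emptyset$, the conjecture implies *weak weak approximation*: $X(k)$ is dense in $\prod_{v\notin\Sigma}X(k_v)$ for some finite set $\Sigma$.

### Previous results

- Swinnerton-Dyer [SD] proved $2$-adic density for three diagonal quartics over $\mathbf Q$.
- Pannekoek [Pa] found a Kummer surface with $X(\mathbf Q)$ dense in $X(\mathbf Q_p)$ for each single prime $p\equiv3\pmod4$, $p>7$. He found another with simultaneous density at 331 primes.
- Konstantinou, Navone and Spencer [KNS] have the strongest results, for $\operatorname{Kum}(E\times E)$ over $\mathbf Q$. They prove density at each single large prime if $E$ is non-CM with a rational point of order two, and at each single prime for $y^2=x^3-x$. If $E$ is non-CM without such a point, they construct an infinite set of primes at which simultaneous density holds.
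- The Hilbert property, a consequence of weak weak approximation, is known for many K3 surfaces [CZ, De, GM].

Work on the Hasse principle, such as [SSD, HS], concerns the existence of points and does not determine their closure. To my knowledge, no K3 surface over a number field with a rational point was known to satisfy Skorobogatov's conjecture, or even weak weak approximation.

### New results

Let $k$ be an imaginary quadratic field with ring of integers $\mathcal O$. Let $E:y^2=f(x)$ be an elliptic curve over $k$ with $\operatorname{End}_kE=\mathcal O$. Such curves exist exactly for the nine fields of class number one. The Kummer surface $X=\operatorname{Kum}(E\times E)$ is the K3 surface birational to $z^2=f(x_1)f(x_2)$. Write $\mathfrak p_v$ for the prime ideal of a finite place $v$.

**Theorem A.** *Let $\Sigma$ be the set of finite places $v$ such that $N\mathfrak p_v-1$ divides $\#\mathcal O^\times$. Then $X(k)$ is dense in $\prod_{v\notin\Sigma}X(k_v)$, the complex place included.*

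**Theorem B.** *The set $X(k)$ is dense in $X(\mathbf A_k)$ in each of the following cases.*

1. *$k=\mathbf Q(\sqrt{-d})$ with $d\in\{19,43,67,163\}$.*
2. *$k=\mathbf Q(i)$ and $X$ is given by*
$$z^2=(x_1^3+Dx_1)(x_2^3+Dx_2),$$
*where $D\in\mathbf Z[i]$ is prime to $5$ and is not a square in $\mathbf Q_2(i)$.*

In (2) one can take any prime $D\equiv3\pmod 8$. The Galois action on the Néron–Severi group cuts out $k(\sqrt D)$, so these surfaces are pairwise non-isomorphic over $k$. Their Weil restrictions are simply connected projective fourfolds over $\mathbf Q$, with trivial canonical bundle, that satisfy weak approximation.

**Theorem C.** *Let $k=\mathbf Q(\sqrt{-3})$ and let $X$ be the K3 surface $z^2=(x_1^3+2)(x_2^3+2)$. Then*
$$\overline{X(k)}=X(\mathbf A_k)^{\mathrm{Br}}\subsetneq X(\mathbf A_k)^{\mathrm{Br}_1}=X(\mathbf A_k).$$

Here $\mathrm{Br}_1$ is the algebraic Brauer group. Newton [Ne] found the transcendental obstruction on this surface over $\mathbf Q$. The closure of $X(k)$ is described explicitly in Section 6.

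I do not obtain weak weak approximation over $\mathbf Q$. There the method gives the following.

**Theorem D.** *For the K3 surface $z^2=(x_1^3-x_1)(x_2^3-x_2)$, the set $X(\mathbf Q)$ is dense in $\prod_{p\equiv3\ (4)}X(\mathbf Q_p)$.*

### Method

Complex multiplication makes the groups of local points on the twists of $E$ cyclic modules at almost all places. It follows that the $k$-rational curves in one $\operatorname{SL}_2(\mathcal O)$-orbit are dense in almost every $X(k_v)$. This step builds on Pannekoek's use of procyclic twists, and is in the spirit of [BT2].

Each of these curves satisfies weak approximation, but different places need different curves. The main new tool, Proposition 3.1, changes the curve at one place while fixing the point at all other places. It uses the multiplication maps of a genus one fibration, which also appear in [BT1, SD]. We apply them on fibres whose component group at $v$ has order divisible by a very large prime.

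## 2. The surface and its local points

In Sections 2 and 4 we allow either the setting above, or $k=\mathbf Q$, $\mathcal O=\mathbf Z$ and an elliptic curve $E$ with a rational point of order two. In both cases $\mathcal O$ is a principal ideal domain. We normalise its action on $\operatorname{Lie}E$ to be the one given by $\mathcal O\subset k$. Put $\widehat{\mathcal O}=\prod_v\mathcal O_v$ and $A=E\times E$.

### 2.1. Curves and fibrations

For $T,T'\in E[2]$, let $C_{T,T'}\subset X$ be the exceptional curve over $(T,T')$. Let $H_T$ and $V_T$ be the smooth rational curves that come from $E\times\{T\}$ and $\{T\}\times E$. Put
$$C=C_{0,0}=\mathbf P(\operatorname{Lie}A),\qquad H=H_0,\qquad o=C\cap H.$$

The group $\operatorname{SL}_2(\mathcal O)$ acts on $X$ by $k$-automorphisms, and is transitive on $C(k)$. A *line* is a curve $gH$ with $g\in\operatorname{SL}_2(\mathcal O)$. It meets $C$ transversally at $g(o)$.

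A *crossing curve* is a $k$-morphism $\gamma:\mathbf P^1\to X$, with image not contained in $C$, such that $\gamma^*C$ has multiplicity one at some $k$-point. Lines are crossing curves. We use two further facts.

- If $M\in M_2(\mathcal O)$ and $\det M\neq0$, the rational self-map of $X$ induced by $M$ preserves $C$ and is étale near $C$. So it sends crossing curves to crossing curves.
- The polar divisors of $x_1$ and $x_2$ are $2V_0+\sum_T C_{0,T}$ and $2H_0+\sum_T C_{T,0}$. Their supports meet exactly in $C$. So $\gamma$ is crossing if $x_1\circ\gamma$ and $x_2\circ\gamma$ have simple poles at a common $k$-point.

**Lemma 2.1.** *For each $T\in E(k)[2]$ there is a genus one fibration $X\to\mathbf P^1_k$ with a fibre of type $I_n$ containing $C$, $H$ and $H_T$.*

*Proof.* A cycle of smooth rational curves on a K3 surface is a fibre of a genus one fibration [Hu, Ch. 2, §3]. If the cycle is defined over $k$, so is its linear system. It therefore suffices to find a cycle. The first and third cycles below occur in Oguiso's classification [Og].

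If $E(k)$ contains a point $T$ of order two, take
$$H,\ C,\ V_0,\ C_{0,T},\ H_T,\ C_{T,T},\ V_T,\ C_{T,0}.$$
This covers $k=\mathbf Q$. It also covers $\mathbf Q(i)$, $\mathbf Q(\sqrt{-2})$ and $\mathbf Q(\sqrt{-7})$, where $\mathcal O$ has an element of norm $2$. We may now assume $E(k)[2]=0$.

For $\mathbf Q(\sqrt{-3})$ and $\mathbf Q(\sqrt{-11})$, choose $\alpha\in\mathcal O$ of norm $3$. Its graph meets $E\times0$ transversally at the origin and at one pair of opposite points of order three. The corresponding line forms a triangle with $H$ and $C$.

In the four remaining fields $2$ is inert. Galois acts on $E[2]\simeq\mathbf F_4$ by scalars, so it permutes the roots $e_1,e_2,e_3$ of $f$ cyclically. The Möbius transformation $\rho$ with $\rho(e_i)=e_{i+1}$ is therefore defined over $k$. Since $j(E)\ne0$, we have $\rho(\infty)\ne\infty$.

Now $X$ is a double cover of the blow-up of $\mathbf P^1\times\mathbf P^1$ at the sixteen points $\{e_1,e_2,e_3,\infty\}^2$. It is branched along the strict transforms of the eight rulings through these points. The strict transform of the graph of $\rho$ meets the branch locus transversally, exactly at $(\infty,\rho\infty)$ and $(\rho^{-1}\infty,\infty)$. Its preimage $B$ is thus a smooth rational curve, and $H,C,V_0,B$ is a cycle. ∎

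### 2.2. Local points

Let $v$ be a finite place. The points of $X(k_v)$ off the exceptional curves form the disjoint union of the spaces
$$\bigl(E^d(k_v)^2\smallsetminus A[2]\bigr)/\pm1,\qquad d\in k_v^\times/k_v^{\times2},$$
where $E^d$ is the quadratic twist. We call $d$ the *type* of a point.

Let $W_v\subset X(k_v)$ be the set of points represented by non-torsion pairs $(P,Q)$. It is open and dense, and $\operatorname{GL}_2(\widehat{\mathcal O})$ acts on it continuously. Define
$$W_v^+=\{\,g(P,T)\in W_v:\ g\in\operatorname{SL}_2(\widehat{\mathcal O}),\ P\in E^d(k_v)\text{ for some }d,\ T\in E(k)[2]\,\}.$$

The profinite $\widehat{\mathcal O}$-module $E^d(k_v)$ is the product of its primary parts. The logarithm identifies an open submodule with $\mathcal O_v$. Hence the $\mathfrak p_v$-primary part is the direct sum of $\mathcal O_v$ and a finite module. The other primary parts are finite, and almost all are zero.

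**Lemma 2.2.** *Suppose that $k$ is imaginary quadratic.*

1. *If $E^d(k_v)[\mathfrak p_v^\infty]\subset E(k)[2]$, every point of $W_v$ of type $d$ lies in $W_v^+$.*
2. *If $E^d(k_v)[\mathfrak p_v]\ne0$, then $N\mathfrak p_v-1$ divides $\#\mathcal O^\times$. If moreover $E$ has good reduction at $v$, then $N\mathfrak p_v\le3$.*

*Proof.* (1) Every finite submodule of $E^d[\mathfrak q^\infty]\simeq k_{\mathfrak q}/\mathcal O_{\mathfrak q}$ is cyclic. Of two elements of a cyclic $\mathcal O_{\mathfrak q}$-module, one is a multiple of the other. So some element of $\operatorname{SL}_2(\mathcal O_{\mathfrak q})$ takes the pair to the form $(*,0)$. Apply this to the $\mathfrak q$-primary part for each $\mathfrak q\ne\mathfrak p_v$, and to the $\mathfrak p_v$-primary part modulo torsion.

(2) By [ST, Theorem 6], $E^d$ acquires good reduction over an extension of $k_v^{\mathrm{ur}}$ of degree $e$ dividing $\#\mathcal O^\times$. If $E$ has good reduction at $v$, we can take $e\le2$.

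Let $\varpi$ generate $\mathfrak p_v$. On the formal group of the good model, $[\varpi](z)=\varpi z+\cdots$. The reduction of $[\varpi]$ is purely inseparable of degree $N\mathfrak p_v$. Indeed, either it is inseparable of prime degree, or $v$ is inert and the reduction is supersingular.

By Weierstrass preparation, the $N\mathfrak p_v-1$ nonzero points of $E^d[\mathfrak p_v]$ lie in the formal group, and the valuations of their parameters sum to $v(\varpi)=1$. The group $\mathcal O_v^\times$ permutes these points transitively and preserves valuations. Each valuation is therefore $1/(N\mathfrak p_v-1)$. If one of the points is $k_v$-rational, then $N\mathfrak p_v-1$ divides $e$. ∎

### 2.3. Slices

Fix a finite set $S$ of finite places, and let $Z$ be the closure of $X(k)$ in $\prod_{w\in S}X(k_w)$. For $v\in S$ and $x'=(x_w)_{w\in S\smallsetminus\{v\}}$, define the *slice*
$$Y(x')=\{y\in X(k_v):(y,x')\in Z\}.$$
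It is a closed subset of $X(k_v)$.

**Lemma 2.3.** *Suppose that $x_w\in W_w$ for all $w\neq v$. Then $Y(x')\cap W_v$ is open, and is stable under an open subgroup $\Gamma_v\subset\operatorname{GL}_2(\mathcal O_v)$. It does not change when $x'$ is replaced by a sufficiently close point.*

*Proof.* Matrices in $M_2(\mathcal O)$ send rational points to rational points wherever they are defined, and they approximate every element of $\operatorname{GL}_2(\widehat{\mathcal O})$. So $Z\cap\prod_wW_w$ is stable under the diagonal action of $\operatorname{GL}_2(\widehat{\mathcal O})$.

Choose $n\ge1$ such that $\mathfrak p_v^n$ kills the $\mathfrak p_v$-primary part of $E^d(k_w)$ for all $w\in S\smallsetminus\{v\}$ and all $d$. Put
$$\Gamma_v=1+\mathfrak p_v^nM_2(\mathcal O_v)\subset\operatorname{GL}_2(\widehat{\mathcal O}).$$
This group acts trivially on $W_w$ for $w\ne v$. Its orbits on $W_v$ are open, because $\mathfrak p_v^n\mathcal O_vP$ is open in $E^d(k_v)$ whenever $P$ has infinite order.

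Define $\Gamma_w$ in the same way for every $w\in S$. Then $Z\cap\prod_wW_w$ is stable under $\prod_w\Gamma_w$ acting factor by factor. All the assertions follow. ∎

## 3. Moving one place at a time

In this section $X$ may be any smooth projective surface over a number field $k$. The set $Z$ and its slices are defined as in §2.3.

Call a set of positive integers *large* if it has infinitely many elements in every residue class to every modulus. Let $D\subset X$ be a smooth curve, with local parameter $s$ at $b\in D(k_v)$. Say that $Y\subset X(k_v)$ is *thick along $D$ at $b$* if there is a large set $I$ with the following property: every $y\in D(k_v)$ close enough to $b$, with $v(s(y))\in I$, is an interior point of $Y$ in $X(k_v)$. Changing $s$ only translates $I$.

**Proposition 3.1.** *Let $\pi:X\to\mathbf P^1_k$ be a genus one fibration whose fibre $\Phi=\pi^{-1}(0)$ has type $I_n$, $n\ge2$. Let $\Theta$ be a component of $\Phi$ defined over $k$, and let $b\in\Theta(k)$ be a node of $\Phi$. Suppose that each coordinate $x_w$ of $x'$ lies on a smooth fibre, and that $Y=Y(x')$ is thick along $\Theta$ at $b$. Then there is a large set $J$ such that*
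$$Y\supset\{y\in X(k_v):v(\pi(y))\in J\}.$$
*Consequently:*

- *(a) $Y$ contains $\Theta'(k_v)$ for every component $\Theta'$ of $\Phi$ defined over $k$.*
- *(b) If a smooth curve meets $\Phi$ transversally at a smooth $k$-point of $\Phi$, then $Y$ is thick along that curve at that point.*

*Proof.* Put $F=k_v$ and $X_t=\pi^{-1}(t)$.

**Step 1: multiplication maps.** Choose a divisor $\Delta$ on $X$, defined over $k$, of degree $\delta>0$ on the fibres. For $y$ on a smooth fibre $X_t$, put
$$\varphi(y)=[\delta y-\Delta|_{X_t}]\in\operatorname{Jac}X_t.$$
For $r\in\mathbf Z$, the map $y\mapsto y+r\varphi(y)$ is a $k$-morphism on the union of the smooth fibres. So it preserves the set of points of $Z$ whose coordinates all lie on smooth fibres. The local points of the Jacobians form profinite groups, and $Z$ is closed. The same statement therefore holds for $r\in\widehat{\mathbf Z}$.

For every sufficiently large prime $N$, the finitely many groups $(\operatorname{Jac}X_{\pi(x_w)})(k_w)$ have trivial $N$-primary part. Taking $r\in\mathbf Z_N\subset\widehat{\mathbf Z}$ then fixes $x'$. So for $y$ on a smooth fibre,
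$$y\in Y\ \Longrightarrow\ y+\mathbf Z_N\varphi(y)\subset Y.\tag{3.1}$$

**Step 2: Tate uniformisation.** Take as origin an analytic section of $\pi$ through a point of $\Theta(F)$ that is not a node. Work over the henselian discrete valuation ring $F\{t\}$ of convergent power series. Contracting the other components of $\Phi$ gives a minimal Weierstrass model with split multiplicative reduction.

Let $q(t)\in F\{t\}$ be the Tate parameter determined by $j(X_t)$. It vanishes to order $n$, so
$$v(q(t))=n\,v(t)+c$$
for small $t\ne0$ and a constant $c$. The Tate curve with parameter $q(t)$ is also a minimal model with split multiplicative reduction. The two curves differ by a quadratic twist. Since both are split, the twist is by a unit with square residue, and so is trivial. Thus the two models are isomorphic over $F\{t\}$.

For small $t\neq0$ we obtain group isomorphisms [Si, V.3]
$$u_t:F^\times/q(t)^{\mathbf Z}\xrightarrow{\sim}X_t(F).$$
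As $q\to0$, Tate's series converge to $\bigl(z/(1-z)^2,\ z^2/(1-z)^3\bigr)$, uniformly on each set $v(z)=i\neq0$. Hence $u_t(z)\to u_0(z)$ uniformly on these sets, where $u_0:\mathbf P^1\to\Theta$ is an isomorphism taking $0,\infty$ to the nodes. Replacing $z$ by $1/z$ if necessary, we may assume $u_0(0)=b$.

**Step 3: filling whole fibres.** Fix $e\ge1$. By thickness, we can choose a finite set $I_e$ of positive integers, with two elements in each class modulo $e$, such that $u_0(z)$ is interior to $Y$ whenever $v(z)\in I_e$. By compactness, for all sufficiently small $t\ne0$,
$$v(z)\in I_e\ \Longrightarrow\ u_t(z)\in Y.\tag{3.2}$$

We claim that $X_t(F)\subset Y$ whenever $v(q(t))=eN$ with $N$ a sufficiently large prime, say $N\ge N_0(e)$. We take $N$ so large that (3.1) and (3.2) apply, that $N>\max I_e$, and that $N$ is prime to $e\delta$ and to the pro-order of $\mathcal O_v^\times$.

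Then $q(t)=\eta^N$ for some $\eta\in F^\times$ with $v(\eta)=e$. The $N$-primary part of $F^\times/q(t)^{\mathbf Z}$ is the group $\langle\eta\rangle$ of order $N$. An element has nontrivial $N$-component exactly when its valuation is not divisible by $N$.

Under the uniformisation, $\varphi(u_t(z))=c_tz^\delta$ for some $c_t\in F^\times$. At most one $i\in I_e$ satisfies $\delta i+v(c_t)\equiv0\pmod N$. Given any $z'\in F^\times$, choose $i\in I_e$, different from this exceptional value, with $i\equiv v(z')\pmod e$. Put
$$z=z'\eta^{(i-v(z'))/e}.$$
Then $u_t(z)\in Y$ by (3.2), and $\mathbf Z_N\varphi(u_t(z))=\langle\eta\rangle$. By (3.1), $u_t(z')\in Y$. This proves the claim.

**Step 4: conclusion.** Let $J$ be the set of $h\geq1$ such that $nh+c=eN$ for some $e\geq1$ and some prime $N\ge N_0(e)$. We take each $N_0(e)$ large enough that $v(t)=h$ forces $t$ to be small in the sense above.

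For a progression $h=h_0+mj$, put $e=\gcd(nh_0+c,nm)$. By Dirichlet's theorem, $(nh+c)/e$ is prime for infinitely many $j$. So $J$ is large.

The map $\pi$ is a submersion at smooth points of $\Phi$, and $Y$ is closed. This gives (a). For (b), the set $\{v(\pi(y))\in J\}$ is open, and $\pi$ restricts to a local parameter on the curve. ∎

## 4. The approximation theorem

We return to $X=\operatorname{Kum}(E\times E)$.

**Theorem 4.1.** *Let $\gamma$ be a crossing curve and let $S=S_1\sqcup S_2$ be a finite set of finite places. Then*
$$Z\supset\prod_{v\in S_1}W_v^+\times\prod_{v\in S_2}\bigl(\gamma(\mathbf P^1(k_v))\cap W_v\bigr).$$

*Proof.* After applying an element of $\operatorname{SL}_2(\mathcal O)$, we may assume that $\gamma$ crosses $C$ at $o$. We fix $S$ and induct on $\#S_1$. The case $S_1=\emptyset$ is weak approximation on $\mathbf P^1$.

For the induction step, let $x'\in\prod_{w\ne v}W_w$ and put $Y^\circ=Y(x')\cap W_v$. Suppose that $Y^\circ$ contains $\gamma(\mathbf P^1(k_v))\cap W_v$. We must show that $Y^\circ\supset W_v^+$.

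**From $\gamma$ to $H$.** Let $\ell_1,\ell_2$ be the logarithms on the two factors of $A$. Then $(\ell_1^2,\ell_2/\ell_1)$ are analytic coordinates on $X(k_v)$ at $o$. The first vanishes along $C$ and the second along $H$. All points near $o$ and off $C$ lie in $W_v$.

Near its crossing point, $\gamma$ is a graph over the first coordinate. For small $c\in\mathcal O_v$, the matrix $\left(\begin{smallmatrix}1&0\\c&1\end{smallmatrix}\right)\in\Gamma_v$ adds $c$ to the second coordinate. By Lemma 2.3, the open set $Y^\circ$ contains a punctured neighbourhood of $o$ in $H(k_v)$. So it is thick along $H$ at $o$.

**From $H$ to other curves.** Let $T\in E(k)[2]$, and let $\pi$ and $\Phi$ be the fibration and fibre of Lemma 2.1. Let $g\in\operatorname{SL}_2(\mathcal O)$ be such that $g(o)$ is not one of the two nodes of $\Phi$ on $C$. By Lemma 2.3 we may move $x'$, without changing $Y^\circ$, so that its coordinates lie on smooth fibres of both $\pi$ and $\pi\circ g^{-1}$.

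The line $gH$ meets $\Phi$ transversally at $g(o)$. Proposition 3.1(b), applied to $\pi$, shows that the slice is thick along $gH$ at $g(o)$. This point is a node of the fibre $g\Phi$ of $\pi\circ g^{-1}$. Proposition 3.1(a), applied to that fibration, gives
$$gH_T(k_v)\cap W_v\subset Y^\circ.$$

**Passing to the limit.** The group $\operatorname{SL}_2(\mathcal O)$ is dense in $\operatorname{SL}_2(\widehat{\mathcal O})$, since each $\operatorname{SL}_2(\mathcal O/m)$ is generated by elementary matrices. The matrices allowed above are still dense: multiply on the right by $\left(\begin{smallmatrix}1&0\\m&1\end{smallmatrix}\right)$ with $m$ highly divisible. Since $Y^\circ$ is closed in $W_v$, it contains $W_v^+$. ∎

The complex place imposes no further condition.

**Lemma 4.2.** *Let $k$ be imaginary quadratic and $S\neq\emptyset$. If an open set $U\subset\prod_{v\in S}W_v$ contains a rational point, then the rational points in $U$ are dense in $X(\mathbf C)$.*

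*Proof.* Represent the point by $(P,Q)\in E^d(k)^2$ with $d\in k^\times$. By symmetry, assume that $P$ has infinite order. For $m$ sufficiently divisible, all the points $(P+m\alpha P,\ Q+m\beta P)$ with $\alpha,\beta\in\mathcal O$ lie in $U$.

The closure of $m\mathcal OP$ in $E^d(\mathbf C)$ is an infinite compact Lie group. Its Lie algebra is a nonzero $\mathcal O$-stable real subspace of $\mathbf C$, so it is $\mathbf C$. The points above are therefore dense in $E^d(\mathbf C)^2$. ∎

## 5. Proofs of Theorems A, B and D

Apply Theorem 4.1 with $\gamma=H$ and $S_2=\emptyset$, together with Lemma 4.2. It then suffices to show that $W_v^+=W_v$ at every finite place in question.

**Theorem A** follows at once from Lemma 2.2.

**Theorem B.** In case (1), $\mathcal O^\times=\{\pm1\}$ and both $2$ and $3$ are inert. So $\Sigma$ is empty.

In case (2), $\Sigma$ consists of $1+i$ and $2\pm i$. At $2\pm i$ the curve $y^2=x^3+Dx$ has good reduction, so Lemma 2.2 applies. At $\mathfrak p_v=(1+i)$, the group $E^d[\mathfrak p_v^2]=E[2]$ is not $k_v$-rational, because $-D$ is not a square in $k_v$. Hence
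$$E^d(k_v)[\mathfrak p_v^\infty]=\{0,(0,0)\}\subset E(k)[2]$$
for every $d$, and Lemma 2.2(1) applies. ∎

**Theorem D.** Let $E:y^2=x^3-x$ and $p\equiv3\pmod4$. Lemma 2.2(2) over $\mathbf Q(i)$ shows that $E^d(\mathbf Q_p)$ has no $p$-torsion.

An element of the local Galois group that moves $i$ anticommutes with the endomorphism $[i]$. So it can act trivially on $E^d[m]$ only if $m\le2$. All odd primary parts of $E^d(\mathbf Q_p)$ are therefore procyclic. The $2$-primary part is cyclic modulo a subgroup of $E[2]=E(\mathbf Q)[2]$. The argument of Lemma 2.2(1) now gives $W_p^+=W_p$. ∎

## 6. Proof of Theorem C

Let $\omega$ be a primitive cube root of unity and put $\lambda=1+2\omega$, so that $\lambda^2=-3$. Let $F=k_\lambda$, with valuation $v(\lambda)=1$. Take $E:y^2+y=x^3$. After rescaling coordinates, the surface of Theorem C is $\operatorname{Kum}(E\times E)$, with affine model
$$4x_1^3+1=t^2(4x_2^3+1).\tag{6.1}$$

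The curve $E$ has good reduction outside $\lambda$, and $E(k)[2]=0$. The point $T_0=(0,0)$ generates $E[\lambda]$, and $T=(-1,\omega)$ generates the $\mathcal O$-module $E[3]$. In particular, no nontrivial quadratic twist of $E_F$ has a nonzero $F$-rational $\lambda$-torsion point.

By Lemma 2.2, $W_w^+=W_w$ for all finite $w\ne\lambda$, and $W_\lambda^+$ contains every point of $W_\lambda$ of nontrivial type. It remains to study pairs in $E(F)^2$.

### 6.1. The module $E(F)$

Let $z=-x/y$ be the formal parameter, and let $E_n$ be the subgroup of the formal group on which $v(z)\ge n$. The formal group law commutes with $[\omega](z)=\omega z$, so $[\lambda](z)\in\lambda z+z^4\mathcal O_\lambda[[z]]$. Hence $E_n=\lambda^{n-1}E_1$, and $E_1$ is free over $\mathcal O_\lambda$ on any point $R$ with $v(z(R))=1$. Fix such an $R$.

For $R'=(x,y)\in E_1$, the addition law gives
$$x(T_0+R')=-\frac y{x^2},\qquad x(T+R')+1=\frac{-\lambda y+3x+1-\omega}{(x+1)^2}.$$
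Substituting $-1/y=z^3+z^6+\cdots$ and $x=-zy$, we find
$$x(T_0+R')=\psi_0(z),\qquad x(T+R')=-1+\lambda\psi_1(z),\tag{6.2}$$
with $\psi_0,\psi_1\in z+z^2\mathcal O_\lambda[[z]]$. Both series are bijective isometries of $\lambda\mathcal O_\lambda$.

An integral point cannot have $x\equiv1\pmod\lambda$, since $4x^3+1$ must be a square. So either $x\equiv0\pmod\lambda$, or $x\equiv-\omega^j\pmod{\lambda^2}$ for some $j$. By (6.2),
$$E(F)=\mathcal O_\lambda R\oplus(\mathcal O/3)T,\qquad \textstyle\bigwedge^2_{\mathcal O_\lambda}E(F)=(\mathcal O/3)\,R\wedge T.$$

Let $\Omega\subset W_\lambda$ be the nonempty compact open set of points represented by pairs $(P,Q)\in E(F)^2$ with $P\wedge Q\ne0$. We shall prove
$$\overline{X(k)}=X(\mathbf A_k)^{\mathrm{Br}}=\{(x_w):x_\lambda\notin\Omega\}.\tag{6.3}$$

### 6.2. The obstruction

A class in $\operatorname{Br}X$ is constant on $C$ and on each line, since these are copies of $\mathbf P^1_k$. Suppose it vanishes on $C$. Then it vanishes on every line, and by continuity on every $W_w^+$. So it can take nonzero values only at $\lambda$, and within $W_\lambda$ only on points of trivial type.

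For $U\in E[3]$, push the torsor $[3]:E\to E$ forward along the Weil pairing with $U$. This gives $\tau_U\in H^1(E,\mu_3)$. Its evaluation is a homomorphism $f_U:E(F)\to F^\times/F^{\times3}$, and $f_U(\alpha P)=f_{\bar\alpha U}(P)$. With a suitable sign convention, $f_U$ is computed away from $0$ and $U$ by the equation of the tangent line at $U$, taken monic in $y$.

Identify $\mu_3$ with $\mathbf Z/3$. For $\alpha\in\mathcal O$ put
$$\mathcal B_\alpha=\mathrm{pr}_1^*\alpha^*\tau_T\cup\mathrm{pr}_2^*\tau_T\in\operatorname{Br}(A)[3].$$
This class is invariant under $-1$. So it is the pullback of
$$\mathcal A_\alpha=-\operatorname{cores}_{k(A)/k(X)}\mathcal B_\alpha.$$
A nonzero residue of order three survives in a quadratic extension, so $\mathcal A_\alpha\in\operatorname{Br}X$. It vanishes on $C$, because $\mathcal B_\alpha$ vanishes at the origin.

The value of $\mathcal A_\alpha$ at $(P,Q)\in E(F)^2$ is $\beta(\alpha P,Q)$, where $\beta(P,Q)$ is the cubic Hilbert symbol of $f_T(P)$ and $f_T(Q)$. The diagonal is a line, so $\beta(\alpha P,P)=0$ for all $\alpha$ and $P$. By polarisation, $\beta$ is alternating and $\beta(\alpha P,Q)=\beta(P,\alpha Q)$. Hence
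$$\beta(P,Q)=\chi(P\wedge Q)$$
for an additive character $\chi$.

We claim that $\chi(\lambda R\wedge T)\ne0$. Since $\bar\lambda T=\pm T_0$, this value is, up to sign, the Hilbert symbol of $f_{T_0}(R)$ and $f_T(-T)$.

- The element $f_T(-T)=\omega^2-\omega$ has valuation one.
- Modulo cubes, $f_{T_0}(R)=y(R)$ is a unit congruent to $1-z(R)^3$ modulo $\lambda^4$. We have $(1+\lambda h)^3\equiv1+\lambda^3(h^3-h)\pmod{\lambda^4}$, and $h^3-h\pm1$ is irreducible over $\mathbf F_3$. So a cube root of this unit generates the unramified cubic extension of $F$.

The symbol is therefore nontrivial. If $P\wedge Q\ne0$, some $\alpha\in\mathcal O$ satisfies $\alpha P\wedge Q=\lambda R\wedge T$. So every adelic point with $x_\lambda\in\Omega$ is obstructed.

Algebraic classes give no obstruction. Normalise such a class to vanish on $C$. The group $\operatorname{NS}(A_{\bar k})$ is torsion-free with trivial Galois action, so the pullback of the class to $A$ comes from $H^1(k,A^\vee)$. Its evaluation on $A(F)$ is then given by the Tate pairing [Ma], and is a homomorphism. This homomorphism vanishes on $E\times0$ and $0\times E$, so it is zero.

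### 6.3. Reduction to four modules

Define the submodules
$$N_c=\langle T+c\lambda R,\ 3R\rangle\quad(c=0,\pm1),\qquad N_\infty=\lambda E(F).$$

**Lemma 6.1.** *Each of these four modules is generated by a pair $(P_0,Q_0)$ that represents a point of $\gamma(\mathbf P^1(F))$, for some crossing curve $\gamma$.*

We first deduce (6.3). The set $W_\lambda\smallsetminus\Omega$ is dense in $X(F)\smallsetminus\Omega$. By Lemma 4.2, it suffices to approximate a point of this set together with arbitrary points of finitely many other $W_w$. For points of $W_\lambda^+$ this is Theorem 4.1.

So let $(P,Q)\in E(F)^2$ be a non-torsion pair with $P\wedge Q=0$. An element of $\operatorname{SL}_2(\mathcal O_\lambda)$ takes it to $(aR+bT,\ b'T)$, where $3\mid ab'$. There are three cases.

- If $3\mid b'$, the point lies in $W_\lambda^+$.
- If $b'$ is a unit, then $3\mid a$, so $P,Q\in N_0$.
- If $v(b')=1$, then $\lambda\mid a$. When $\lambda\mid b$ we have $P,Q\in N_\infty$. Otherwise $P,Q\in N_c$, where $a/b\equiv c\lambda\pmod{\lambda^2}$.

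In the last two cases, Lemma 6.1 gives $(P,Q)=M(P_0,Q_0)$ for some $M\in M_2(\mathcal O_\lambda)$. Approximate $M$ by $M'\in M_2(\mathcal O)$ with $\det M'\ne0$. Then apply Theorem 4.1 to the crossing curve $M'\circ\gamma$, with $S_2=\{\lambda\}$. This proves (6.3).

It remains to prove Lemma 6.1. The module generated by a pair depends only on the two $x$-coordinates, so signs will not matter.

### 6.4. The modules $N_0$ and $N_{\pm1}$

For fixed $t$, equation (6.1) is a plane cubic. Send a point to the third intersection of its tangent line with this cubic. With $\xi_i=4x_i^3$, this rational self-map of $X$ is
$$x_1'=-\tfrac12x_1(1+\theta),\qquad x_2'=-\tfrac12x_2(1-\theta),\qquad \theta=\frac{3(\xi_2-\xi_1)}{2\xi_1\xi_2+\xi_1+\xi_2}.$$
Let $\gamma$ be its restriction to the line $\{(P,4P)\}$. At $P=0$, the functions $x_1,x_2$ on this line have simple poles and $\theta$ vanishes. So $\gamma$ is a crossing curve.

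Put $a=x(T+c\lambda R)$, so that $a\equiv-1\pmod{\lambda^3}$ and $v(1-2a)=2$. By (6.2) there is a generator $R_1$ of $E_1$ such that $P=T+R_1$ has $x(P)=-2a$. Since $4P=T+4R_1$, the coordinates $x_1=x(P)$ and $x_2=x(4P)$ satisfy $v(x_1-x_2)=4$.

Both $x_i$ are congruent to $-1$ modulo $\lambda^2$, so $\xi_i\equiv-4\pmod{\lambda^4}$. The denominator of $\theta$ is then congruent to $24$ modulo $\lambda^4$, and has valuation $2$. Also $v(\xi_2-\xi_1)=6$. Thus $v(\theta)=6$, and
$$x_1'\equiv a\pmod{\lambda^6},\qquad v(x_1'-x_2')=4.$$
By (6.2), the image pair is $(T+R_1',\,T+R_2')$ up to signs. Here $R_1'\equiv c\lambda R\pmod{E_3}$, and $R_1'-R_2'$ generates $E_3=3E_1$. So the pair generates $N_c$.

### 6.5. The module $N_\infty$

The surface
$$a^3+b^3=2(s^6-1)\tag{6.4}$$
maps to (6.1) by $x_1=a/2$, $x_2=-b/(2s^2)$, $t=s^3$. Introduce new coordinates $h,w$ by
$$a+b=\frac{s^2-1}h,\qquad a-b=\frac w{\lambda h}.\tag{6.5}$$
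Then (6.4) becomes the family of genus one curves
$$G_h:\quad w^2=(s^2-1)^2-8h^3(s^4+s^2+1)=(1-8h^3)(s^2-1)^2-24h^3s^2.$$
We take $O=(s,w)=(\omega,\omega^2-1)$ as origin on $G_h$.

**Construction of the curve.** A classical identity says that $a_0=\sigma^2+\sigma-1$ and $b_0=\sigma^2-\sigma-1$ satisfy $a_0^3+b_0^3=2(\sigma^6-1)$. The tangent construction gives a second solution $(a_1(\sigma),a_1(-\sigma))$. With $u=\sigma^2-1$,
$$a_1(\sigma)=\frac{a_0(a_0^3+2b_0^3)}{a_0^3-b_0^3}=\frac{(u+\sigma)(3u^3-3u^2\sigma+9u\sigma^2-\sigma^3)}{2\sigma(3u^2+\sigma^2)}.$$

The triple $(a,b,s)=(a_1(\sigma),\ \omega^2a_1(-\sigma),\ \sigma)$ solves (6.4). It defines a function $h(\sigma)$ and a point $\Pi(\sigma)\in G_{h(\sigma)}$. Let $\gamma$ be the curve in $X$ obtained from the point $[-3]\Pi(\sigma)$.

**The curve is crossing.** At $\sigma=0$ we have $2\sigma a_1(\sigma)=1$. By (6.5), $h(\sigma)$ has a simple zero there, with leading term $-2\sigma/(1-\omega^2)$, and $\Pi(0)=(0,-1)$.

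The curve $G_0$ consists of the two components $w=\pm(s^2-1)$, which meet at $s=\pm1$. Both $O$ and $\Pi(0)$ are smooth points on $w=s^2-1$. The smooth part of this component is the group $\mathbf G_m$, with coordinate
$$\frac{s-1}{\lambda(s+1)}.$$
This coordinate is $-1/\lambda$ at $\Pi(0)$. So it is $-\lambda^3$ at $[-3]\Pi(0)$, which gives $s=-4/5$. By (6.5), $a$ and $b$ have simple poles along $\gamma$ at $\sigma=0$. So do $x_1$ and $x_2$, and $\gamma$ is a crossing curve.

**The local point.** Take $\sigma=3(1-\omega^2)/2$, which has valuation $3$. The formula for $a_1$ gives $2\sigma a_1(\pm\sigma)\equiv\pm1\pmod{\lambda^3}$. Hence
$$h/3\equiv-1,\qquad \Pi\equiv(0,-1)\pmod\lambda.$$

Choose $\rho=\sqrt{1-8h^3}\equiv1\pmod\lambda$, and put $m_\pm=(\rho(s^2-1)\pm w)/s$. Near each of the two nodes of its reduction, $G_h$ has the equation
$$m_+m_-=24h^3,\qquad v(24h^3)=8.$$
The special fibre of its minimal regular model is therefore a cycle $\Theta_0,\dots,\Theta_{15}$. We number it so that $\Theta_0$ is the component $w=s^2-1$, and so that for $1\le j\le7$ the component $\Theta_j$ receives the points with $s\equiv1$ and $v(m_+)=j$.

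The origin $O$ lies on $\Theta_1$, since $v(\omega^2-1)=1$. The point $\Pi$ lies on $\Theta_0$, so its class in the component group $\mathbf Z/16$ is $-1$. Therefore $[-3]\Pi$ lies on $\Theta_4$.

At this point $v(m_+)=v(m_-)=4$, and
$$(m_+/9)(m_-/9)=8(h/3)^3\equiv1\pmod\lambda.$$
The residue field is $\mathbf F_3$, so $m_+/9\equiv m_-/9\pmod\lambda$. Thus $v(s^2-1)=4$ and $v(w)\ge5$. By (6.5), $v(a+b)=2$ and $v(a-b)\ge2$. Consequently
$$v(x_1)\geq2,\qquad v(x_2)\ge2,\qquad v(x_1-x_2)=2.$$

By (6.2), the corresponding pair is $(T_0+R_1,\,T_0+R_2)$ up to signs, where $R_1,R_2\in E_2$ and $R_1-R_2$ generates $E_2$. This pair generates $\langle T_0\rangle\oplus E_2=N_\infty$. This completes the proof of Lemma 6.1 and of Theorem C. ∎
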